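# Local Convexity and the Complexity of Annealed MCMC for Bayesian Inversion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Complexity bounds for Markov chain Monte Carlo (MCMC) in Bayesian inverse problems are of two kinds. The first kind applies widely, but grows exponentially with the number of observations. The second is polynomial, but requires the posterior to be close to a log-concave measure. For the standard elliptic problem this has been verified only under very smooth priors.

We obtain polynomial bounds from local information alone. Suppose that the data are revealed in small increments and that a Markov chain is run after each one. We show that if each chain forgets a single step of its predecessor, then the procedure samples the posterior. This local property is also necessary for the chains to mix. It follows that an annealed Langevin method, started from the prior, has polynomial complexity provided that, at each noise level, the negative log posterior is with high probability strictly convex *at the point which generated the data*. No convexity on a region carrying the posterior is assumed. We apply this to a diffusion equation with a fixed log-normal prior and $k$ noisy pressure measurements. For almost every coefficient drawn from the prior, the posterior can be sampled to any inverse polynomial accuracy in work polynomial in $k$. With one source, in two or three dimensions, this holds for Matérn smoothness $\nu>1$. With two planar flows it holds for every $\nu>0$.

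## 1 Introduction

Consider the recovery of a function $u$ from data
$$\delta=\mathcal G(u)+\vartheta, \tag{1}$$
where $\mathcal G$ involves the solution of a partial differential equation (PDE) and $\vartheta$ is standard Gaussian noise. A prior $\rho$ gives rise to the posterior $\rho^\delta(du)\propto e^{-\Phi(u;\delta)}\rho(du)$, with $\Phi=\frac12|\delta-\mathcal G(u)|^2$. Hoang, Schwab and Stuart [19] analysed the cost of computing with $\rho^\delta$ for a model elliptic problem. They showed that, for fixed data, a multilevel MCMC method is essentially as cheap as one forward solve. Other priors and samplers are treated in [9, 16, 18].

The constants in these results depend on the data. In [19] they involve $\exp(\sup\Phi)$, which is exponential in the number $k$ of observations, and the authors note that their sampler loses its efficiency when $\Phi$ varies substantially. This leaves the question of whether Bayesian inversion is tractable when the data are informative.

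Nickl and Wang [23] gave a positive answer for a Schrödinger equation, and their method was developed in [3, 5, 22]. One shows that the posterior concentrates on a convex set on which it is log-concave, and starts a Langevin algorithm in that set. For the diffusion equation the local analysis is in [22, Section 5.3], and Wang [26] recently supplied a polynomial time initializer. These results concern priors which are truncated and rescaled according to the sample size, and they require Sobolev smoothness at least $22$ (see [26, Section 1]). The priors used in subsurface flow are much rougher; the exponential covariance of [9] is typical. Local convexity does not in general prevent slow mixing from a cold start [4].

The purpose of this paper is to remove the need for a region of log-concavity. We show that it is enough to examine the Hessian at the true parameter, provided that this is done at every noise level above the given one.

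### 1.1 Overview of Paper

The argument has three parts.

The first is a local-to-global principle for arbitrary Markov chains, Theorem 8. The true parameter is an exact sample from every posterior formed from part of the data. A chain started there is stationary, so its trajectory is a path of typical points. If the chain for the next posterior forgets small perturbations of typical points, then it cannot distinguish the two ends of this path. By induction, the algorithm stays close to a chain restarted from the truth at every stage. The errors of the stages add, and are not amplified.

The second part, Theorem 12, deduces this forgetting property for Langevin chains from positivity of one random matrix, the Hessian at the truth. At that point the residual is exactly white noise, so the condition is explicit and involves two derivatives of the forward map at a draw from the prior.

The third part, Theorem 16, verifies the condition for two elliptic problems. Problem (A) has one source, as in [19]. Problem (B) has two planar flows driven from the boundary. In the table, $\beta=\nu+d/2$ is the Sobolev index of the Cameron–Martin space of the prior, and $d$ is the space dimension.

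| | [19] | [22, 26] | Problem (A) | Problem (B) |
|---|---|---|---|---|
| Prior | fixed, uniform | Gaussian, depends on $k$ | fixed, Gaussian | fixed, Gaussian |
| Smoothness | Lipschitz draws | $\beta\ge22$ | $\beta>1+d/2$ | $\beta>1$ |
| Valid for | all data | each smooth truth | $\rho$-a.e. truth | $\rho$-a.e. truth |
| Work in $k$ | exponential | polynomial | polynomial | polynomial |

The range for (A) is that in which posterior consistency was proved in [14] and polynomial time point estimators were constructed in [26]. The range for (B) contains every Matérn prior with continuous sample paths. The third row records a difference in the type of guarantee: ours concerns rough truths drawn from the prior.

Several ingredients come from earlier work. Xun, Gupta and Price [27] analyse Langevin dynamics annealed over synthetic noisier data, for linear measurements and priors which are nearly log-concave on large balls. They also perturb a preliminary estimate so that it can be treated as an observation. We use both devices. The data path is a form of stochastic localization [11], and the fact that the truth is a posterior sample underlies the test in [12]. Annealing has been analysed through weak Poincaré inequalities in [8, 20, 21]; these are global inequalities, which must be established for each model. Comparison of neighbouring states is path coupling [7], and coupling against a stationary chain appears in [17]. Those arguments require contraction for all neighbouring pairs, or between a typical state and an arbitrary one. Theorem 8 involves only typical neighbouring pairs and is, to our knowledge, new.

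Section 2 formulates the elliptic problems. Sections 3, 4 and 5 contain Theorems 8, 12 and 16 respectively, and Section 6 concludes. The estimates stated in Section 2 are proved in Appendices A–C.

### 1.2 Overview of Notation

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(D)$, and $\|\mu-\mu'\|_{\rm TV}=\sup_A|\mu(A)-\mu'(A)|$. The constants in $\lesssim$ are absolute in Section 4. Elsewhere they may depend on the fixed ingredients of the problem and on a radius $R$, but not on $k$. A quantity is *negligible* if it is $O(k^{-q})$ for every $q$.

Arithmetic operations, elementary functions, Gaussian and uniform random numbers, and evaluations of the source and of the prior's basis functions each have unit cost.

If two joint laws of parameter and data are within $\varepsilon$ in total variation, then by the triangle inequality their posteriors satisfy, under either law,
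$$\mathbb E\|\rho^\delta-\tilde\rho^\delta\|_{\rm TV}\le2\varepsilon. \tag{2}$$

## 2 Elliptic Inverse Problem and Approximations

### 2.1 Forward Problem

Let $D=(0,1)^d$. Fix closed cubes $D_0,D_1\subset D$ with $D_0$ in the interior of $D_1$. For $u$ supported in $D_0$ we consider
$$LP:=-\nabla\cdot(K\nabla P)=f\ \text{ in }D,\qquad K=e^u, \tag{3}$$
in two settings.

- **(A)** $d\in\{2,3\}$, $f\in C^1(\bar D)$ is positive on $\bar D$, and $P=0$ on $\partial D$. We put $\beta_0=1+d/2$ and $P_\partial=0$.
- **(B)** $d=2$, $f=0$, and $P=(P_1,P_2)$ with $P_i=x_i$ on $\partial D$. We put $\beta_0=1$ and $P_\partial(x)=x$.

In (B), equations hold componentwise and norms and products are summed over components. The inverse $L^{-1}$ is taken with zero boundary values. We let $e_m$, $m\in\mathbb N^d$, be the orthonormal Dirichlet eigenfunctions of $-\Delta$ on $D$, with eigenvalues $\mu_m=\pi^2|m|^2$.

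### 2.2 Bayesian Elliptic Inverse Problem

Let $k$ be the $d$-th power of an integer, and divide $D$ into $k$ equal cubic cells. The data are
$$\delta_i=\mathcal O_i(P)+\vartheta_i,\qquad i=1,\dots,k, \tag{4}$$
where $\mathcal O_i$ is the mean over the $i$-th cell and the $\vartheta_i$ are independent standard Gaussians. Let $\Pi$ be the orthogonal projection onto cellwise constant functions. Then $\sum_i|\mathcal O_i(v)|^2=k\|\Pi v\|^2$ and $\|v-\Pi v\|\le k^{-1/d}\|\nabla v\|$.

**Assumption 1.** *Under $\rho$ we have $u=\sum_{j\ge1}\lambda_jz_j\psi_j$, with $z_j$ independent standard Gaussians and $\lambda_1\ge\lambda_2\ge\dots>0$. The $\psi_j$ are orthonormal in $L^2(D)$ and supported in $D_0$. For some $\beta>\beta_0$,*
$$\Big\|\sum_j\lambda_j\alpha_j\psi_j\Big\|_{H^\beta(\mathbb R^d)}\lesssim|\alpha|\qquad\text{for all }\alpha\in\ell^2 .$$

This covers Gaussian wavelet series. It also covers a Whittle–Matérn field of smoothness $\nu=\beta-d/2$, with any variance and correlation length, multiplied by a smooth cut-off.

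Fix $a$ with $1<a<\min(2,\beta-d/2)$ in (A) and $0<a<\min(1,\beta-1)$ in (B). Fix $\gamma$ with $0<2\gamma<\min(a,1)$. Let $B_R$ be the set of $u$ supported in $D_0$ with $\|u\|_{C^a}\le R$.

**Proposition 2.** *Under Assumption 1, $\lambda_j\lesssim j^{-\beta/d}$. Furthermore, there is $\gamma_0>0$ with the following property. Let $\phi_j$ be supported in $D_0$, let $0<s\lesssim1$, and suppose that $r_\alpha=\sum\alpha_j\phi_j$ satisfies $\|r_\alpha\|_{H^\beta}\lesssim|\alpha|$ and $\|r_\alpha\|\le s|\alpha|$. Then*
$$\|r_\alpha\|_{C^a}\lesssim s^{\gamma_0}|\alpha|,\qquad \mathbb P\Big(\Big\|\sum z_j\phi_j\Big\|_{C^a}>y\Big)\le C\exp\big(-y^2/(Cs^{2\gamma_0})\big).$$

In particular $\rho(B_R)\to1$ as $R\to\infty$.

### 2.3 Approximation of the Forward Problem

Given $p_1>0$, let $J$ be the number of indices with $\lambda_j\ge k^{-p_1}$. It is at most polynomial in $k$. The *truncated model* is (4) with $u$ replaced by $u^J=\sum_{j\le J}\lambda_jz_j\psi_j$. The energy estimate gives
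$$\|P(u)-P(u^J)\|\lesssim e^{C\|u\|_\infty+C\|u^J\|_\infty}\|u-u^J\|_\infty .$$
Apply Proposition 2 to $u$, $u^J$ and $u-u^J$. It follows that the laws of $(z,\delta)$ in the full and truncated models differ in total variation by at most
$$\sqrt k\;\mathbb E\|P(u)-P(u^J)\|\lesssim k^{1/2-p_1\gamma_0}. \tag{5}$$

Define the noise field $\Theta=\sqrt k\sum_i\vartheta_i\mathbf 1_i$, where $\mathbf 1_i$ is the indicator of the $i$-th cell, and let $Z=L^{-1}\Theta$. Put $\Xi=\sup_{D_0}|\nabla Z|$ if $d=2$, and $\Xi=\sup_{D_0}|Z|$ if $d=3$.

**Proposition 3.** *The following hold uniformly over $u\in B_R$.*

1. *$\nabla P$ is bounded in $C^{2\gamma}$ on each compact subset of $D$.*
2. *$\sum_m\mu_m^{1+\gamma}|\langle P-P_\partial,e_m\rangle|^2\lesssim1$. Piecewise linear finite elements of meshwidth $h$, with one-point quadrature, approximate $P$ within $O(h^\gamma)$ in $H^1(D)$.*
3. *For each $\eta>0$ the probability that $\Xi>k^\eta$ is negligible.*

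### 2.4 Stability

The derivative of $u\mapsto P$ in the direction $r$ is the solution $v\in H^1_0(D)$ of
$$Lv=\nabla\cdot(Kr\nabla P). \tag{6}$$
Thus $\|\nabla v\|$ is equivalent to $\|\nabla\cdot(Kr\nabla P)\|_{H^{-1}}$.

**Proposition 4.** *Let $u\in B_R$ and let $r$ be supported in $D_1$. Whenever the norms of $r$ on the right are finite, and $r\in L^2$,*
$$\|\nabla v\|^2\lesssim\|v\|\,\|r\|_{H^1}\qquad\text{in (A) and (B)}, \tag{7}$$
$$\|r\|^2\lesssim\|\nabla v\|\,\|r\|_{H^1},\qquad \|r\|^2\lesssim\|v\|\,\|r\|_{H^2}\qquad\text{in (A)}, \tag{8}$$
$$\|r\|\lesssim\|\nabla v\|\qquad\text{in (B)}. \tag{9}$$

We also need a crude estimate of $u$, for which any algebraic rate will do. It is obtained by the plug-in approach of [26]. From now on $s=k^{-\gamma^2/300}$.

**Proposition 5.** *Consider the truncated model, and write $u$ for $u^J$.*

1. *There is an estimator $\hat u\in{\rm span}(\psi_1,\dots,\psi_J)$, computed from $\delta$ in polynomially many operations, such that $\mathbb P(u\in B_R,\ \|\hat u-u\|>s^2)$ is negligible for each $R$.*
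2. *If $u'$ is a posterior draw, independent of $u$ given $\delta$, then $\mathbb P(u\in B_R,\ \|u'-u\|>s^2)$ is negligible for each $R$.*

## 3 Local Forgetting and Global Convergence

The results of this section hold for any prior $\rho$ on a standard Borel space, and for any Markov chains.

### 3.1 Data Revealed in Stages

Let $u\sim\rho$. Suppose that the data consist of increments $y_1,\dots,y_N$ which, given $u$, are independent with positive densities $p_j(\cdot|u)$. Write $y^j=(y_1,\dots,y_j)$, and let $\rho_j$ be the law of $u$ given $y^j$, so that $\rho_0=\rho$. No increment is allowed to be very informative.

**Assumption 6.** *For all $j,u,u'$ we have $\int p_j(y|u)^2/p_j(y|u')\,dy\le\Gamma^2$.*

For $0\le j\le N$ let $M_j$ be a Markov kernel which depends measurably on $y^j$ and leaves $\rho_j$ invariant. Fix a number of steps $n$. For $1\le j\le N$ let $Q_j$ be any kernel depending measurably on $y^j$; it represents the implementation of $M_j^n$. The algorithm draws from $\rho$ and applies $Q_1,Q_2,\dots$ in turn. After stage $j$ its state has law $\nu_j=\rho Q_1\cdots Q_j$.

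Given $u$ and the data, draw $u_j^+\sim M_{j-1}(u,\cdot)$. Define
$$\begin{aligned}
\tau_j&=\mathbb E\|M_j^n(u,\cdot)-\rho_j\|_{\rm TV},\\
\eta_j&=\mathbb E\|M_j^n(u,\cdot)-M_j^n(u_j^+,\cdot)\|_{\rm TV},\\
\zeta_j&=\mathbb E\|M_j^n(u,\cdot)-Q_j(u,\cdot)\|_{\rm TV}.
\end{aligned}\tag{10}$$
Here $\tau_j$ measures mixing from a typical point, which is a global property. The coefficient $\eta_j$ measures only whether a single step is forgotten, and $\zeta_j$ is the discretization error.

**Proposition 7.** *Let Assumption 6 hold. Given $u$ and the data, let $X_0=u,X_1,X_2,\dots$ be a chain with kernel $M_{j-1}$. For every $i\ge0$ and every measurable $\varphi$ with values in $[0,1]$,*
$$\mathbb E\,\varphi(X_i,X_{i+1},y^j)\le\Gamma\big(\mathbb E\,\varphi(u,u_j^+,y^j)\big)^{1/2}.$$

*Proof.* Given the chain and $y^{j-1}$, the increment $y_j$ has density $p_j(\cdot|X_0)$. The Cauchy–Schwarz inequality, Assumption 6 and $\varphi^2\le\varphi$ give
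$$\int\varphi(X_i,X_{i+1},y^{j-1},y)\,p_j(y|X_0)\,dy\le\Gamma\Big(\int\varphi(X_i,X_{i+1},y^{j-1},y)\,p_j(y|X_i)\,dy\Big)^{1/2}.$$
Given $y^{j-1}$ we have $X_0\sim\rho_{j-1}$, so the chain is stationary. Hence $(X_i,X_{i+1},y^{j-1})$ has the law of $(u,u_j^+,y^{j-1})$. The integral on the right therefore has expectation $\mathbb E\varphi(u,u_j^+,y^j)$, and Jensen's inequality completes the proof. □

### 3.2 Error Analysis

**Theorem 8.** *Let Assumption 6 hold, and put*
$$E_j=\tau_0+\Gamma\sum_{i=1}^j\big(n\sqrt{\eta_i}+\sqrt{\zeta_i}\big).$$
*Then, for every $j$,*
$$\mathbb E\|\nu_j-\rho_j\|_{\rm TV}\le E_j,\qquad\tau_j\le2E_j .$$
*Conversely, $\eta_j\le\tau_j+\Gamma\sqrt{\tau_j}$ for $j\ge1$.*

*Proof.* We compare the algorithm with the chain started from the truth. Let
$$\varepsilon_j=\mathbb E\|\nu_j-M_j^n(u,\cdot)\|_{\rm TV},$$
so that $\varepsilon_0=\tau_0$. Markov kernels do not increase total variation, and $\nu_j=\nu_{j-1}Q_j$. Hence
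$$\varepsilon_j\le\varepsilon_{j-1}+\mathbb E\|(M_{j-1}^nQ_j)(u,\cdot)-M_j^n(u,\cdot)\|_{\rm TV}.$$
With $X_i$ as in Proposition 7, the measure $(M_{j-1}^nQ_j)(u,\cdot)$ is the conditional expectation of $Q_j(X_n,\cdot)$ given $(u,y^j)$. By convexity and the triangle inequality, the last term is at most
$$\mathbb E\|Q_j(X_n,\cdot)-M_j^n(X_n,\cdot)\|_{\rm TV}+\sum_{i=0}^{n-1}\mathbb E\|M_j^n(X_{i+1},\cdot)-M_j^n(X_i,\cdot)\|_{\rm TV}.$$
Proposition 7 bounds this by $\Gamma(\sqrt{\zeta_j}+n\sqrt{\eta_j})$. Thus $\varepsilon_j\le E_j$.

The measure $\nu_j$ depends only on $y^j$, and by invariance $\mathbb E[M_j^n(u,\cdot)\,|\,y^j]=\rho_j$. Jensen's inequality gives $\mathbb E\|\nu_j-\rho_j\|_{\rm TV}\le\varepsilon_j$, and then $\tau_j\le2\varepsilon_j$.

For the converse, $\eta_j\le\tau_j+\mathbb E\|M_j^n(X_1,\cdot)-\rho_j\|_{\rm TV}$. Proposition 7 with $i=1$ bounds the last term by $\Gamma\sqrt{\tau_j}$. □

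**Remark 9.** Take $Q_j=M_j^n$. Suppose that $n$, $N$ and $\Gamma$ are polynomial in the size of the problem, and that $\tau_0$ is superpolynomially small. Then $\max_j\tau_j$ is superpolynomially small if and only if $\max_j\eta_j$ is. In this sense mixing and local forgetting are equivalent along the data path. There is no such equivalence for a single measure, as a mixture of two distant Gaussians shows.

## 4 Annealed Langevin MCMC

### 4.1 Derivation of the Method

Let $z\sim N(0,I)$ in $\mathbb R^J$, let $G$ be a measurable map into a Euclidean space, and let $\delta=G(z)+T^{-1/2}\vartheta$. We embed the data in the process
$$Y_t=tG(z)+W_t,\qquad0\le t\le T,\qquad Y_T=T\delta,$$
where $W$ is a Brownian motion independent of $z$. Given $(z,\delta)$, the process $Y$ is a Brownian bridge from $0$ to $T\delta$. It can therefore be simulated from $\delta$ alone. The law of $z$ given $Y_{[0,t]}$ has density proportional to $e^{-V_t}$, where
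$$V_t(x)=\tfrac12|x|^2+\tfrac t2|G(x)|^2-Y_t\cdot G(x). \tag{11}$$
For $t=T$ this is the posterior $\rho^\delta$. At the truth,
$$\nabla^2V_t(z)=I+t\,G'(z)^{\mathsf T}G'(z)-\sum_iW_{t,i}\,\nabla^2G_i(z). \tag{12}$$

Let $b_t(x)$ be an approximation of $\nabla V_t(x)$, measurable in $(Y_t,x)$, and let $\Lambda$ be a large integer. Call a point $x$ *$t$-good* if
$$\nabla^2V_t(x)\succeq2\Lambda^{-1}I$$
and if, on the open ball of radius $\Lambda^{-2}$ about $x$, the following bounds hold:

- $G$ is $C^3$ and $|G|\le\Lambda$;
- the first three derivatives of $V_t$ have operator norm at most $\Lambda$;
- $|b_t-\nabla V_t|\le\Lambda^{-70}$.

**Assumption 10.** *We have $J,T\le\Lambda$. For each $t\in[0,T]$, the point $z$ is $t$-good with probability at least $1-\Lambda^{-101}$.*

Put $N=4\Lambda^3$, $t_j=jT/N$ and $h=\Lambda^{-70}$. The *annealed Langevin method* simulates $Y_{t_1},\dots,Y_{t_N}$ from $\delta$ and draws $x\sim N(0,I)$. Then, for $j=1,\dots,N$ in turn, it performs $\Lambda^{72}$ steps
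$$x\leftarrow x-h\,b_{t_j}(x)+\sqrt{2h}\,\xi \tag{13}$$
with independent standard Gaussian vectors $\xi$. Let $Q_j$ be the kernel of stage $j$, and let $\nu^\delta$ be the law of the output given $\delta$.

### 4.2 Computational Complexity

For the analysis we use the Metropolis-adjusted Langevin chain [24] for $V_t$. It proposes $x-h\nabla V_t(x)+\sqrt{2h}\,\xi$, with the gradient set to zero wherever it is undefined, and it leaves $e^{-V_t}$ invariant. Let $M_j$ consist of $\Lambda^{63}$ steps of this chain at $t=t_j$, and let $n=\Lambda^9$. The coupling below is of the type used in [10].

**Proposition 11.** *Let Assumption 10 hold, with $\Lambda$ larger than an absolute constant. Then $\tau_0,\eta_j,\zeta_j\lesssim\Lambda^{-29}$ for all $j\geq 1$.*

*Proof.* Consider first a single step. Let $x$ be $t$-good and drop the index $t$. On the ball of radius $\Lambda^{-2}$ about $x$ we have $\Lambda^{-1}I\preceq\nabla^2V\preceq\Lambda I$. Hence ${\rm id}-h\nabla V$ is Lipschitz there with constant $1-h/\Lambda$.

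Let $|x'-x|\le\Lambda^{-2}/2$, and let $x'+y$ be the proposal from $x'$. Except with probability $e^{-\Lambda}$ we have $|\xi|\le\Lambda$. Then $|y|\le2\Lambda\sqrt h$, so the proposal lies in the ball. With $g_0=\nabla V(x')$ and $g_1=\nabla V(x'+y)$, the logarithm of the acceptance ratio is
$$V(x')-V(x'+y)+\tfrac12y\cdot(g_0+g_1)+\tfrac h4\big(|g_0|^2-|g_1|^2\big).$$
By the error bound for the trapezoidal rule, its modulus is at most
$$\tfrac1{12}\Lambda|y|^3+\tfrac12h\Lambda^2|y|\le\Lambda^4h^{3/2}=\Lambda^{-101}.$$
A proposal from $x'$ is thus rejected with probability $O(\Lambda^{-101})$.

Now start the adjusted chain for $V_t$ from $z$. By invariance, each of its states has the same joint law with $Y_t$ as $z$ does. Therefore, outside an event of probability $O(\Lambda^{-29})$, the states visited in $\Lambda^{72}$ steps are all $t$-good and no proposal is rejected.

*Bound on $\zeta_j$.* From a good point, one adjusted step and one step of (13) differ in total variation by $O(\Lambda^{-101}+\sqrt h\,\Lambda^{-70})$. Coupling the two chains step by step gives $\zeta_j\lesssim\Lambda^{-29}$.

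*Bound on $\eta_j$.* The point $z_j^+$ is reached from $z$ in $\Lambda^{63}$ steps at $t=t_{j-1}$, of total duration $\Lambda^{-7}$. Except with probability $O(\Lambda^{-29})$, the drift contributes at most $\Lambda^{-6}$ to the displacement and the Gaussian increments contribute at most $\sqrt2\,\Lambda^{-5/2}$. Hence $|z_j^+-z|\le\Lambda^{-2}/2$.

Run two adjusted chains at $t=t_j$, from $z$ and from $z_j^+$, with the same fresh Gaussian vectors. As long as the first chain is at a good point and both chains accept, their distance contracts by the factor $1-h/\Lambda$. In particular the second chain stays within $\Lambda^{-2}/2$ of the first, so the rejection bound applies to it too. Except with probability $O(\Lambda^{-29})$, the distance after $\Lambda^{72}-1$ steps is $O(e^{-\Lambda})$. The final Gaussian proposals then differ in total variation by $O(e^{-\Lambda}h^{-1/2})$. Thus $\eta_j\lesssim\Lambda^{-29}$.

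*Bound on $\tau_0$.* Use the same coupling at $t=0$, with the second chain started from an independent prior draw. Both chains are stationary, so outside an event of probability $O(\Lambda^{-29})$ they visit only good points and never reject. Since $V_0(x)=|x|^2/2$, their distance is initially at most $2\Lambda$ and contracts by $1-h$ at each step. We conclude as before. □

**Theorem 12.** *Let Assumption 10 hold, with $\Lambda$ larger than an absolute constant. The annealed Langevin method, started from the prior, uses $4\Lambda^{75}$ evaluations of the drift and satisfies*
$$\mathbb E\|\nu^\delta-\rho^\delta\|_{\rm TV}\le\Lambda^{-1}.$$

*Proof.* Replace $G$ by $G\,\mathbf 1_{\{|G|\le\Lambda\}}$, keeping the same functions $b_t$. This preserves Assumption 10 and changes the law of $(z,Y)$ by at most $\Lambda^{-101}$. By (2), it changes the expected error by at most $3\Lambda^{-101}$. We may therefore suppose that $|G|\le\Lambda$ everywhere.

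Given $z$, the increments $y_j=Y_{t_j}-Y_{t_{j-1}}$ are independent with law $N\big(\frac TNG(z),\frac TNI\big)$. The integral in Assumption 6 equals $\exp\big(\frac TN|G(z)-G(z')|^2\big)\le e$. Theorem 8 and Proposition 11 give
$$\mathbb E\|\nu_N-\rho_N\|_{\rm TV}\lesssim\Lambda^3\,\Lambda^9\,\Lambda^{-29/2}=\Lambda^{-5/2}.$$
Finally $\rho_N=\rho^\delta$ and $\nu^\delta=\mathbb E[\nu_N|\delta]$, so the claim follows by convexity. □

**Remark 13.** The convexity in Assumption 10 can be checked from the derivatives of $G$ alone. Put $H=I+tG'(z)^{\mathsf T}G'(z)$ and
$$\kappa_t(z)^2=t\,\Big\|\sum_i\big(H^{-1/2}\nabla^2G_i(z)H^{-1/2}\big)^2\Big\|_{\rm op}.$$
By (12) and the tail bound for Gaussian matrix series [25], $\nabla^2V_t(z)\succeq H/2$ except with conditional probability $Je^{-1/(8\kappa_t(z)^2)}$. It thus suffices that $\kappa_t(z)^2\le c/\log\Lambda$, for a small absolute $c$, outside a set of prior probability $\Lambda^{-102}$.

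## 5 Annealed MCMC for the Elliptic Problem

We work in the truncated model until the last step of the proof of Theorem 16. We write $u$ for $u^J$ and identify it with its coefficient vector in the basis $\psi_1,\dots,\psi_J$.

### 5.1 An Auxiliary Observation

For $t$ of order one the prior fluctuations are not small, and (12) need not be positive with high probability. We therefore add an observation $\omega=u+s\xi$, with $\xi\sim N(0,I)$, which will be removed in Section 5.3. Given $\omega$,
$$u=\bar u+\sum_{j\le J}\tilde\lambda_jx_j\psi_j,\qquad\tilde\lambda_j^{-2}=\lambda_j^{-2}+s^{-2},\qquad\bar u=s^{-2}\sum_{j\le J}\tilde\lambda_j^2\omega_j\psi_j, \tag{14}$$
with $x\sim N(0,I)$. Conditionally on $\omega$, the pair $(x,k^{-1/2}\delta)$ is a model of the kind studied in Section 4, with
$$T=k,\qquad G(x)=k^{-1/2}\big(\mathcal O_i(P)\big)_{i\le k}.$$
Let $\rho^{\delta,\omega}$ be its posterior and $\nu^{\delta,\omega}$ the output law of the annealed Langevin method, both expressed in terms of $u$.

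The directions $r_\alpha=\sum\tilde\lambda_j\alpha_j\psi_j$ satisfy
$$\|r_\alpha\|_{H^\beta}\lesssim|\alpha|,\qquad\|r_\alpha\|\le s|\alpha|. \tag{15}$$
By Proposition 2, the event $\|u-\bar u\|_{C^a}>1$ has negligible conditional probability.

### 5.2 Convexity at the Truth

**Proposition 14.** *Uniformly over $t\in[0,k]$ and over $\omega$ with $\bar u\in B_{R+1}$, we have $\nabla^2V_t(x)\succeq\frac12I$ outside an event of negligible conditional probability.*

*Proof.* We may suppose that $t>0$ and $u\in B_{R+2}$. Normalize $\alpha$ by $|\alpha|^2+t|G'(x)\alpha|^2=1$. Put $r=r_\alpha$, and let $v$ solve (6). Then $\|\Pi v\|=|G'(x)\alpha|\le t^{-1/2}$. By (7) and (15),
$$\|v\|\le\|\Pi v\|+k^{-1/d}\|\nabla v\|\le t^{-1/2}+Ck^{-1/d}\|v\|^{1/2}.$$
Since $k^{-2/d}\le t^{-1/2}$, this implies $\|v\|\lesssim t^{-1/2}$.

The second derivative $v_2\in H^1_0(D)$ of $P$ in the direction $r$ solves
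$$Lv_2=\nabla\cdot\big(K(2r\nabla v+r^2\nabla P)\big).$$
The vector $t^{-1/2}W_t$ is standard Gaussian and independent of $x$. Form $\Theta$, $Z$ and $\Xi$ from it as in Section 2.3. The quadratic form of (12) at $\alpha$ is then $1-\sqrt t\,\langle\Theta,v_2\rangle$, and
$$\langle\Theta,v_2\rangle=-\int K(2r\nabla v+r^2\nabla P)\cdot\nabla Z=\int(2K\nabla r\cdot\nabla v+r^2f)\,Z. \tag{16}$$
The second equality uses (3) and the identity $Lv=K\nabla r\cdot\nabla P-rf$.

We claim that
$$|\langle\Theta,v_2\rangle|\lesssim\Xi\,\|v\|\,\|r\|^{1-\beta_0/\beta}. \tag{17}$$
By (15) and interpolation, $\|r\|_{H^\sigma}\lesssim\|r\|^{1-\sigma/\beta}$ for $0\le\sigma\le\beta$.

If $d=2$, the first form in (16) gives $|\langle\Theta,v_2\rangle|\lesssim\Xi(\|r\|^2+\|\nabla v\|^2)$. In (B), the bracket is $\lesssim\|v\|\|r\|_{H^1}$ by (7) and (9), and $\beta_0=1$. In (A), it is $\lesssim\|v\|\|r\|_{H^2}$ by (7) and (8), and $\beta_0=2$. Both cases give (17).

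If $d=3$, then $\beta_0=5/2$, and the second form in (16) gives $|\langle\Theta,v_2\rangle|\lesssim\Xi(\|\nabla r\|\|\nabla v\|+\|r\|^2)$. By (8), $\|r\|^2\lesssim\|v\|\|r\|^{1-2/\beta}$. This bounds the second term, and also shows that $\|r\|^{1/2+1/\beta}\lesssim\|v\|^{1/2}$. Combining the latter with (7),
$$\|\nabla r\|\|\nabla v\|\lesssim\|v\|^{1/2}\|r\|^{\frac32(1-1/\beta)}\lesssim\|v\|\,\|r\|^{1-5/(2\beta)}.$$
This proves (17).

Consequently $\sqrt t\,|\langle\Theta,v_2\rangle|\lesssim\Xi\,s^{1-\beta_0/\beta}$ for all normalized $\alpha$ simultaneously. Since $\beta>\beta_0$ and $s$ is a negative power of $k$, Proposition 3(3) shows that the left side is at most $1/2$ outside a negligible event. □

**Proposition 15.** *Let $\Lambda=k^{p_2}$, with $p_2$ a sufficiently large integer independent of $R$. There is a drift, computable in polynomially many operations, such that for every $R$ and all large $k$,*
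$$\mathbb E\big[\mathbf 1_{B_R}(u)\,\|\nu^{\delta,\omega}-\rho^{\delta,\omega}\|_{\rm TV}\big]\le2\Lambda^{-1}.$$

*Proof.* We verify Assumption 10 conditionally on $\omega$, when $\bar u\in B_{R+1}$. Outside a negligible event we have $u\in B_{R+2}$, $|x|\le J+k$ and $|W_t|\le k^{3/2}$. By Proposition 2, for large $k$ the unit ball about $x$ is then mapped by (14) into $B_{R+3}$.

The map $u\mapsto P$ is smooth from $L^\infty(D)$ to $H^1(D)$, and its derivatives are bounded on bounded sets. Hence $G$ and its first three derivatives are $O(1)$ on this ball. Those of $V_t$ are $O(J+k^{3/2})$, and so at most $\Lambda$.

By Proposition 3(2), finite elements on a refinement of the cells with meshwidth $O(\Lambda^{-201/\gamma})$ evaluate $G$ on the ball within $\Lambda^{-200}$. The cost is polynomial, even with Gaussian elimination. Let $b_t$ be the forward difference gradient, with increment $\Lambda^{-100}$, of the resulting approximation of $V_t$. Its error is $O(\Lambda^{-98})$.

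Proposition 14 supplies the lower bound on the Hessian, so Theorem 12 applies. It remains to note that the event $\{u\in B_R,\ \bar u\notin B_{R+1}\}$ has negligible probability. □

### 5.3 Computational Complexity

A draw from the sampler below consists of the coefficients $z_1,\dots,z_J$. The remaining coefficients are independent standard Gaussians, to be generated as required.

**Theorem 16.** *Consider Problem (A) or (B) under Assumption 1. For every $p>0$ there is a randomized algorithm which, given the $k$ observations $\delta$, returns a draw from a law $\nu^\delta$ in a number of operations polynomial in $k$, and which has the following property. For $\rho$-almost every $u$, when the data are generated from $u$,*
$$\mathbb P\big(\|\nu^\delta-\rho^\delta\|_{\rm TV}>k^{-p}\,\big|\,u\big)\to0\qquad\text{as }k\to\infty .$$

*Proof.* Take $p$ to be an integer. Choose $p_1$ so that (5) is $O(k^{-p-1})$, and choose $p_2\ge6p+6$ as in Proposition 15. The algorithm is as follows.

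1. Compute $\hat u$ from Proposition 5. Draw $\xi\sim N(0,I)$ and put $\hat\omega=\hat u+s\xi$.
2. Generate $n_0=k^{2p+2}$ independent draws from $\nu^{\delta,\hat\omega}$.
3. Accept each draw $u'$ with probability $\mathbf 1_{\{w(u')\ge1/2\}}/(2w(u'))$, where
$$w(u')=\exp\Big(\frac{\xi\cdot(u'-\hat u)}s-\frac{|u'-\hat u|^2}{2s^2}\Big).$$
Return the first accepted draw, or $\hat u$ if there is none.

The work is polynomial in $k$. Fix $R$.

*Replacing $\omega$ by $\hat\omega$.* Given $(u,\delta)$, these vectors are Gaussian with covariance $s^2I$ and means $u$ and $\hat u$. When $|\hat u-u|\le s^2$, their likelihood ratio has second moment at most $e$. The Cauchy–Schwarz inequality and Propositions 5(1) and 15 give
$$\mathbb E\big[\mathbf 1_{B_R}(u)\,\|\nu^{\delta,\hat\omega}-\rho^{\delta,\hat\omega}\|_{\rm TV}\big]\lesssim\Lambda^{-1/2}.$$
On $\{u\in B_R\}$ we may therefore replace the draws in step 2 by exact draws from $\rho^{\delta,\hat\omega}$. The expected cost in total variation is $O(n_0\Lambda^{-1/2})=O(k^{-p-1})$.

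*Removing the auxiliary observation.* Write $\rho^{J,\delta}$ for the posterior of the truncated model. By Bayes' formula,
$$\rho^{\delta,\hat\omega}=A^{-1}w\,\rho^{J,\delta},\qquad A=\int w\,d\rho^{J,\delta}.$$
Let $\pi=\rho^{J,\delta}(w<1/2)$. An exact draw is accepted with probability $(1-\pi)/(2A)$, and an accepted draw has law $\rho^{J,\delta}(\,\cdot\,|\,w\ge1/2)$. The error with exact draws is thus at most
$$\pi+\exp\big(-n_0(1-\pi)/(2A)\big).$$
Averaging over $\xi$ shows that $\mathbb EA=1$, so $\mathbb P(A>k^{p+1})\le k^{-p-1}$.

To bound $\pi$, let $u'\sim\rho^{J,\delta}$ be independent of $(u,\xi)$ given $\delta$. By Proposition 5, on $\{u\in B_R\}$ we have $|u'-\hat u|\le2s^2$ outside a negligible event. Given $u$, $u'$ and $\delta$, the variable $\log w(u')$ is then $N(-\sigma^2/2,\sigma^2)$ with $\sigma\le2s$. Hence $\mathbb E[\mathbf 1_{B_R}(u)\,\pi]$ is negligible. Collecting these bounds and averaging over $\xi$,
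$$\mathbb E\big[\mathbf 1_{B_R}(u)\,\|\nu^\delta-\rho^{J,\delta}\|_{\rm TV}\big]\lesssim k^{-p-1}. \tag{18}$$

*The full model.* We now distinguish $u$ from $u^J$ again. By Proposition 2, the event $\|u-u^J\|_{C^a}>1$ has negligible probability. From (2), (5), (18) and Markov's inequality, in the full model
$$\mathbb P\big(u\in B_{R-1},\ \|\nu^\delta-\rho^\delta\|_{\rm TV}>k^{-p}\big)\lesssim k^{-1}.$$
Since $k$ ranges over $d$-th powers and $d\ge2$, the right side is summable. By Tonelli's theorem, the conditional probabilities given $u$ are summable for $\rho$-almost every $u\in B_{R-1}$. The algorithm does not depend on $R$, so we may let $R\to\infty$. □

**Remark 17.** Averaging $k^{2p}$ independent runs computes the posterior expectation of any bounded function of $z_1,\dots,z_J$ with root mean square error $O(k^{-p})$, for the data covered by the theorem. The total work remains polynomial.

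## 6 Conclusions

We have shown that the complexity of annealed MCMC in a Bayesian model is governed by local quantities:

- for arbitrary chains, mixing along the data path is equivalent to forgetting one step, up to polynomial factors in the error;
- for Langevin chains, it suffices that the Hessian at the truth be positive at every noise level with high probability;
- for the log-normal diffusion problem, the posterior can be sampled in work polynomial in the number of observations, for $\nu>1$ with one source and for all $\nu>0$ with two planar flows.

The results have limitations. They concern data generated from the model, and Theorem 16 makes no claim for a prescribed truth in a prior null set. The exponents are large and have not been optimized, so the theorems settle the complexity class and do not provide practical parameter choices. Theorem 8 applies to the uniform priors of [19], but the criterion of Section 4 uses the curvature of a Gaussian prior, and another way of bounding $\eta_j$ would be needed for them. Problem (A) with $\nu\le1$ is also left open.

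## Appendix A: Regularity of the Prior and of the Forward Problem

*Proof of Proposition 2.* Regard all functions as defined on a torus containing $\bar D$. On ${\rm span}(\psi_1,\dots,\psi_j)$ we have $\|r\|_{H^\beta}\lesssim\lambda_j^{-1}\|r\|$. This space contains a nonzero $r$ orthogonal to the first $j-1$ Fourier modes, for which $\|r\|_{H^\beta}\gtrsim j^{\beta/d}\|r\|$. The bound on $\lambda_j$ follows.

Choose $\beta'<\beta$ and $a'$ with $a<a'<\beta'-d/2$, and put $\gamma_0=1-\beta'/\beta$. Interpolation gives $\|r_\alpha\|_{H^{\beta'}}\lesssim s^{\gamma_0}|\alpha|$, and Sobolev embedding gives the $C^a$ bound.

Let $\phi=\sum z_j\phi_j$. Since $H^{\beta'-a'}\subset L^\infty$, the Gaussian field $(1-\Delta)^{a'/2}\phi$ has pointwise standard deviation $O(s^{\gamma_0})$. Its $L^q$ norm therefore has mean $O(s^{\gamma_0})$ for each finite $q$. For large $q$ this norm controls $\|\phi\|_{C^a}$. Fernique's theorem gives the tail bound. □

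We shall use two facts about fields supported in $D_1$. Multiplication by a $C^{2\gamma}$ function is bounded on $H^\gamma$. Also
$$\sum_m\mu_m^{\gamma-1}\Big|\int F\cdot\nabla e_m\Big|^2\lesssim\|F\|_{H^\gamma}^2. \tag{19}$$
With $0$ in place of $\gamma$ this is Bessel's inequality, and the left side is $\|\nabla\cdot F\|_{H^{-1}}^2$. With $1$ in place of $\gamma$ it follows by integration by parts. Interpolation gives (19).

*Proof of Proposition 3.* Part 1 is the interior Schauder estimate [13, Theorem 8.32].

For part 2, testing (3) with $e_m$ gives
$$\mu_m\langle P-P_\partial,e_m\rangle=\langle f,e_m\rangle-\int(K-1)\nabla P\cdot\nabla e_m .$$
The field $(K-1)\nabla P$ is supported in $D_0$ and bounded in $H^\gamma$, so (19) gives the stated sum. By odd reflection, $P-P_\partial$ is bounded in $H^{1+\gamma}(D)$. Céa's lemma gives the rate $h^\gamma$. The quadrature perturbs $K$ and $f$ by $O(h^{2\gamma})$ in $L^\infty$, which does not affect this rate.

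For part 3, first let $d=2$ and $q>2$. The interior estimates of [13, Section 8.11] bound a Hölder norm of $\nabla L^{-1}g$ on $D_0$ by $C\|g\|_{L^q}$. A cellwise constant $g$ with $\|g\|=1$ has $\|g\|_{L^q}\le k^{1/2-1/q}$. Hence the components of $\nabla Z$ have pointwise standard deviation $O(k^{1/2-1/q})$. Outside a negligible event, their Hölder norms are polynomial in $k$. Choose $q$ with $1/2-1/q<\eta$, and take a union bound over a grid of polynomial size.

If $d=3$, then $K$ is Lipschitz and $D$ is convex. Hence $L^{-1}$ is bounded from $L^2$ to $H^2\subset C^{1/2}$, as in [19, Appendix D]. The same argument applies to $Z$, with standard deviation $O(1)$. □

## Appendix B: Stability of the Linearized Problem

*Proof of Proposition 4.* The set $B_R$ is compact in the uniform topology. By the energy estimate, Proposition 3(1) and interpolation, $u\mapsto P$ is continuous from $B_R$ to $C^1(D_1)$.

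For $r\in H^1$, equations (3) and (6) give $Lv=K\nabla r\cdot\nabla P-rf$. Testing with $v$ proves (7).

For (8) we use the weighted identity of [6]. Testing (3) with $r^2P$ gives
$$\int KP\,\nabla P\cdot\nabla(r^2)=\int r^2\big(fP-K|\nabla P|^2\big).$$
Therefore
$$\int K\nabla v\cdot\nabla(rP)=\int(Lv)\,rP=-\frac12\int r^2\big(K|\nabla P|^2+fP\big).$$
By the strong maximum principle and compactness, $fP$ is bounded below on $D_1$ by a positive constant, uniformly over $B_R$. The left side is $\lesssim\|\nabla v\|\|r\|_{H^1}$. For $r\in H^2$ it also equals $\langle v,L(rP)\rangle$, where
$$L(rP)=rf-2K\nabla r\cdot\nabla P-KP(\Delta r+\nabla u\cdot\nabla r).$$
Since $a>1$, this has norm $\lesssim\|r\|_{H^2}$. This proves (8).

For (9) we use two theorems of Alessandrini and Nesi on pairs of solutions of a planar, uniformly elliptic equation in divergence form. If the boundary values are a homeomorphism onto the boundary of a convex domain, then the pair is a homeomorphism in the interior [1]. If the pair is a local homeomorphism and the coefficients are Hölder continuous, then its Jacobian does not vanish [2]. Hence $\det\nabla P\ne0$ throughout $D$.

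The fields $K\nabla P_i$ are continuous and divergence free. Thus $K\nabla P_i=\nabla^\perp S_i$ for a $C^1$ map $S=(S_1,S_2)$, and $\det\nabla S=K^2\det\nabla P\ne0$. Each point of $D$ has a neighbourhood $O$ which $S$ maps onto a disc by a bi-Lipschitz diffeomorphism. For $\varphi\in H^1_0(S(O))$, a change of variables gives
$$\int_OKr\,\nabla P_1\cdot\nabla(\varphi\circ S)=\pm\int_{S(O)}(r\circ S^{-1})\,\partial_2\varphi ,$$
and the same holds with the indices $1$ and $2$ exchanged. By (6), $\|\nabla(r\circ S^{-1})\|_{H^{-1}(S(O))}\lesssim\|\nabla v\|$.

Nečas' inequality on a disc states that $\inf_c\|g-c\|_{L^2}\lesssim\|\nabla g\|_{H^{-1}}$ for $g\in L^2$ [15, Chapter I, Section 2]. So there are constants $c_O$ with
$$\|r-c_O\|_{L^2(O)}\lesssim\|\nabla v\|.$$
Cover $D_1$ by finitely many such sets, with connected union, including one on which $r=0$. The constants of overlapping sets differ by $O(\|\nabla v\|)$, so all of them are $O(\|\nabla v\|)$.

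This proves $\|r\|\le C\|\nabla\cdot(rK\nabla P)\|_{H^{-1}}$ for each fixed $u$. The inequality persists, with constant $2C$, if $K\nabla P$ is changed by at most $1/(2C)$ in $L^\infty(D_1)$. Compactness of $B_R$ makes the constant uniform. □

## Appendix C: The Preliminary Estimator

Let $\tilde\delta=\sum_i\delta_i\mathbf 1_i=\Pi P+k^{-1/2}\Theta$, and let $N_1=k^{1/20}$. Each component of $\langle\Theta,e_m\rangle$ is Gaussian with variance at most one. Hence, outside a negligible event,
$$|\langle\tilde\delta-P,e_m\rangle|\le k^{-1/3}(1+\|\nabla P\|)\qquad\text{for all }|m|\le N_1. \tag{20}$$

*Proof of Proposition 5(1).* Let $u\in B_R$ and suppose that (20) holds. Put
$$\hat P=P_\partial+\sum_{|m|\le N_1}\langle\tilde\delta-P_\partial,e_m\rangle e_m,\qquad N_2=N_1^{\gamma/3}.$$
By Proposition 3(2),
$$\|\nabla(\hat P-P)\|\lesssim N_1^{-\gamma}+N_1^{1+d/2}k^{-1/3}\lesssim N_2^{-3}.$$

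Fix a smooth $\chi$ which is supported in $D_1$ and equals one on $D_0$. For $c=(c_m)_{|m|\le N_2}$ put $K_c=1+\chi\sum c_me_m$ and
$$\mathcal R(c)^2=\sum_{|m|\le N_2}\mu_m^{-1}\Big|\int K_c\nabla\hat P\cdot\nabla e_m-\langle f,e_m\rangle\Big|^2 .$$
Let $\sigma=1$ in (A) and $\sigma=\gamma$ in (B). Let $\hat c$ minimize the quadratic function
$$\mathcal R(c)^2+N_2^{-2\sigma}\sum_m\mu_m^\sigma c_m^2. \tag{21}$$

Define $\mathcal R_0$ in the same way as $\mathcal R$, with $P$ in place of $\hat P$. By (3), its terms are $\mu_m^{-1}|\int(K_c-K)\nabla P\cdot\nabla e_m|^2$. Bessel's inequality gives
$$|\mathcal R(c)-\mathcal R_0(c)|\le\|K_c\|_\infty\|\nabla(\hat P-P)\|\lesssim(1+|c|)N_2^{-1}.$$

The choice $c_m=\langle K-1,e_m\rangle$ has $\sum\mu_m^\sigma c_m^2\lesssim1$ and $\|K_c-K\|\lesssim N_2^{-\sigma}$. The minimum of (21) is therefore $O(N_2^{-2\sigma})$. It follows that $\|K_{\hat c}\|_{H^\sigma(D)}\lesssim1$ and $\mathcal R_0(\hat c)\lesssim N_2^{-\sigma}$.

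The field $F=(K_{\hat c}-K)\nabla P$ is supported in $D_1$ and bounded in $H^\gamma$. Using $\mathcal R_0$ for $|m|\le N_2$ and (19) for the remaining modes, we find $\|\nabla\cdot F\|_{H^{-1}}\lesssim N_2^{-\gamma}$. Apply (8) or (9) with $r=(K_{\hat c}-K)/K$ to obtain
$$\|K_{\hat c}-K\|\lesssim N_2^{-\gamma/2}=k^{-\gamma^2/120}.$$

Let $\hat u$ be the orthogonal projection of $\log\max(K_{\hat c},1/\log k)$ onto ${\rm span}(\psi_1,\dots,\psi_J)$. For large $k$,
$$\|\hat u-u\|\lesssim k^{-\gamma^2/120}\log k=o(s^2).$$

It remains to count operations. The normal equations for (21) have polynomial size and polynomial condition number. The integrands that occur are piecewise Hölder continuous with polynomially bounded norms; in particular $\|\psi_j\|_{C^a}\lesssim\lambda_j^{-1}\le k^{p_1}$. A composite midpoint rule with polynomially many nodes therefore computes $\hat u$ within $k^{-1}$. □

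*Proof of Proposition 5(2).* The pair $(u',\delta)$ has the same law as $(u,\delta)$. Outside a negligible event, (20) therefore holds for both $P$ and $P'=P(u')$, and by Proposition 2, $\|u'\|_{C^a}\le(\log k)^{2/3}$. With $K'=e^{u'}$, the norms $\|K'\|_{C^a}$, $\|1/K'\|_\infty$ and $\|\nabla P'\|$ are then at most $k^{o(1)}$. Splitting the eigenfunction expansion at $|m|=N_1$ gives, for $u\in B_R$,
$$\|P'-P\|\le\big(N_1^{d/2}k^{-1/3}+N_1^{-1}\big)k^{o(1)}\le N_1^{-1}k^{o(1)}.$$

The field $F=(K-K')\nabla P$ satisfies $\|F\|_{H^\gamma}\le k^{o(1)}$ and $\nabla\cdot F=\nabla\cdot(K'\nabla(P'-P))$. Testing with $P'-P$, and using (19) and interpolation,
$$\int K'|\nabla(P'-P)|^2\lesssim\|F\|_{H^\gamma}\|P'-P\|^\gamma\|\nabla(P'-P)\|^{1-\gamma}\le N_1^{-\gamma}k^{o(1)}.$$
Hence $\|\nabla\cdot F\|_{H^{-1}}\le N_1^{-\gamma/2}k^{o(1)}$. Now (8) or (9), with $r=(K-K')/K$, gives $\|K-K'\|\le N_1^{-\gamma/4}k^{o(1)}$. Since $|u-u'|\le k^{o(1)}|K-K'|$ pointwise, we obtain $\|u-u'\|\le k^{-\gamma/80+o(1)}\le s^2$ for large $k$. □

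## References

[1] G. Alessandrini and V. Nesi. Univalent σ-harmonic mappings. *Arch. Ration. Mech. Anal.* 158 (2001), 155–171.

[2] G. Alessandrini and V. Nesi. Locally invertible σ-harmonic mappings. arXiv:1810.03003, 2018.

[3] R. Altmeyer. Polynomial time guarantees for sampling based posterior inference in high-dimensional generalised linear models. arXiv:2208.13296, 2022.

[4] A. S. Bandeira, A. Maillard, R. Nickl and S. Wang. On free energy barriers in Gaussian priors and failure of cold start MCMC for high-dimensional unimodal distributions. *Phil. Trans. R. Soc. A* 381 (2023), 20220150.

[5] J. Bohr and R. Nickl. On log-concave approximations of high-dimensional posterior measures and stability properties in non-linear inverse problems. arXiv:2105.07835, 2021.

[6] A. Bonito, A. Cohen, R. DeVore, G. Petrova and G. Welper. Diffusion coefficients estimation for elliptic partial differential equations. *SIAM J. Math. Anal.* 49 (2017), 1570–1592.

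[7] R. Bubley and M. Dyer. Path coupling: a technique for proving rapid mixing in Markov chains. *Proc. 38th FOCS* (1997), 223–231.

[8] E. Davies, H. Lee, J. S. Sandhu and J. Shi. Weak Poincaré inequalities via approximate stochastic localization: application to sampling the Sherrington–Kirkpatrick model. arXiv:2607.08160, 2026.

[9] T. J. Dodwell, C. Ketelsen, R. Scheichl and A. L. Teckentrup. A hierarchical multilevel Markov chain Monte Carlo algorithm with applications to uncertainty quantification in subsurface flow. *SIAM/ASA J. Uncertain. Quantif.* 3 (2015), 1075–1108.

[10] A. Eberle. Error bounds for Metropolis–Hastings algorithms applied to perturbations of Gaussian measures in high dimensions. *Ann. Appl. Probab.* 24 (2014), 337–377.

[11] R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.* 23 (2013), 532–569.

[12] J. Geweke. Getting it right: joint distribution tests of posterior simulators. *J. Amer. Statist. Assoc.* 99 (2004), 799–804.

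[13] D. Gilbarg and N. S. Trudinger. *Elliptic Partial Differential Equations of Second Order*. Springer, 2001.

[14] M. Giordano and R. Nickl. Consistency of Bayesian inference with Gaussian process priors in an elliptic inverse problem. *Inverse Problems* 36 (2020), 085001.

[15] V. Girault and P.-A. Raviart. *Finite Element Methods for Navier–Stokes Equations*. Springer, 1986.

[16] M. Hairer, A. M. Stuart and S. J. Vollmer. Spectral gaps for a Metropolis–Hastings algorithm in infinite dimensions. *Ann. Appl. Probab.* 24 (2014), 2455–2490.

[17] T. P. Hayes and E. Vigoda. Coupling with the stationary distribution and improved sampling for colorings and independent sets. *Ann. Appl. Probab.* 16 (2006), 1297–1318.

[18] V. H. Hoang, J. H. Quek and Ch. Schwab. Analysis of a multilevel Markov chain Monte Carlo finite element method for Bayesian inversion of log-normal diffusions. *Inverse Problems* 36 (2020), 035021.

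[19] V. H. Hoang, Ch. Schwab and A. M. Stuart. Complexity analysis of accelerated MCMC methods for Bayesian inversion. *Inverse Problems* 29 (2013), 085010.

[20] Z. Hou, J. Liu and Y. Yu. Simulated annealing and weak Poincaré inequalities with inverse-polynomial accuracy for the Sherrington–Kirkpatrick model. arXiv:2610.09882, 2026.

[21] B. Huang, S. Mohanty, A. Rajaraman and D. X. Wu. Weak Poincaré inequalities, simulated annealing, and sampling from spherical spin glasses. *Proc. 57th STOC*, 2025.

[22] R. Nickl. *Bayesian Non-linear Statistical Inverse Problems*. EMS Press, 2023.

[23] R. Nickl and S. Wang. On polynomial-time computation of high-dimensional posterior measures by Langevin-type algorithms. *J. Eur. Math. Soc.* 26 (2024), 1031–1112.

[24] G. O. Roberts and R. L. Tweedie. Exponential convergence of Langevin distributions and their discrete approximations. *Bernoulli* 2 (1996), 341–363.

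[25] J. A. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12 (2012), 389–434.

[26] S. Wang. Global polynomial-time estimation in statistical nonlinear inverse problems via generalized stability. arXiv:2601.09007, 2026.

[27] Z. Xun, S. Gupta and E. Price. Posterior sampling by combining diffusion models with annealed Langevin dynamics. *NeurIPS*, 2025. arXiv:2510.26324.
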